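\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\fa}{\mathfrak a}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ang}[2]{\langle #1,#2\rangle}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Temperedness and absence of eigenvalues\\ for Anosov and transverse subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

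\begin{abstract}
Let $G$ be a semisimple Lie group of real rank at least two, and $\Gamma$ a subgroup that is Anosov, or merely transverse, with respect to some simple root $\alpha$. We prove that $\Gamma\backslash G/K$ carries no square integrable joint eigenfunction. We also prove that $L^2(\Gamma\backslash G)$ is tempered unless the symmetrized fundamental weight of $\alpha$ is proportional to a root. Both results come from a lower bound for the growth of eigenfunctions at infinity, which we obtain from boundary values and the Holmgren uniqueness principle.
\end{abstract}

\section{Introduction}

This article addresses two questions about a discrete subgroup $\Gamma$ of infinite covolume in a semisimple Lie group $G$.

1. (Continuous spectrum) Which geometric conditions force $L^2(\Gamma\backslash G)$ to be tempered?

2. (Point spectrum) Can the invariant differential operators on $\Gamma\backslash G/K$ have a square integrable joint eigenfunction?

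For geometrically finite hyperbolic manifolds of infinite volume, eigenvalues may occur below the continuous spectrum but not inside it \cite{LP}. We show that higher rank is much more rigid.

\medskip
Throughout, $G$ is a connected real semisimple Lie group with finite center and \emph{real rank at least two}. Let $X=G/K$ be its symmetric space with origin $o$, and $P=MAN$ a minimal parabolic subgroup. We write $\Delta$ for the simple restricted roots, $W$ for the Weyl group, $\rho$ for the half sum of the positive roots with multiplicities, and $\iota=-w_0$ for the opposition involution. We identify $\fa$ with $\fa^*$ by the Killing form. Let $(\omega_\alpha)$ be the basis dual to $\Delta$. For $\alpha\in\Delta$ put
\[
H_\alpha:=\omega_\alpha+\omega_{\iota\alpha},
\]
and let $P_\alpha$ be the parabolic subgroup fixing the endpoint of the ray $\exp(tH_\alpha)o$.

Write $\gamma\in k_\gamma\exp(\kappa(\gamma))K$ with $k_\gamma\in K$ and $\kappa(\gamma)$ dominant. Let $\Lambda\subset G/P_\alpha$ be the set of limits of $k_\gamma P_\alpha$ as $\gamma\to\infty$ in $\Gamma$. Two geometric conditions will be used:
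\begin{align}
&\text{$\alpha(\kappa(\gamma))\to\infty$ as $\gamma\to\infty$, and distinct points of $\Lambda$ are opposite.}\tag{T$_\alpha$}\label{T}\\
&\text{$\Gamma$ acts properly on a nonempty open subset of $G/P$.}\tag{D}\label{D}
\end{align}
Groups satisfying \eqref{T} are called \emph{transverse}, or regular and antipodal. They include all groups that are Anosov or relatively Anosov with respect to a set of roots containing $\alpha$, and all subgroups of these \cite{CZZ,GW,KLP}. We assume neither Zariski density nor torsion-freeness.

The invariant differential operators on $L^2(\Gamma\backslash X)$ have a joint spectral measure $\mathbf E$ on $\fa_{\mathbb C}^*/W$. Its support $\sigma(\Gamma)$ is the \emph{joint spectrum}. We represent its points by parameters $\lambda$ with $\re\lambda$ dominant. The Laplacian acts by $|\rho|^2-\ang\lambda\lambda$, and the tempered parameters are those with $\re\lambda=0$.

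\begin{thmalph}[location of the joint spectrum]\label{thm:A}
Assume \eqref{T}.

\noindent{\rm 1)} If $H_\alpha$ is not proportional to a root, then $\re\lambda=0$ for all $\lambda\in\sigma(\Gamma)$, and $L^2(\Gamma\backslash G)$ is tempered.

\noindent{\rm 2)} If $H_\alpha$ is proportional to a root, then $\re\lambda\in\R_{\ge0}H_\alpha$ for all $\lambda\in\sigma(\Gamma)$.
\end{thmalph}

\begin{remark}
Temperedness of $L^2(\Gamma\backslash G)$ is equivalent to the bound $\psi_\Gamma\le\rho$ for Quint's growth indicator \cite{EO,LWW}. Kim, Minsky and Oh \cite{KMO} conjectured this bound for Borel Anosov groups in higher rank. Lutsko, Weich and Wolf \cite{LWW} proved it outside type $A_2$. The strongest earlier result known to us is due to Wolf \cite{W}. It gives temperedness when the limit cone avoids two walls that are not exchanged by $\iota$, and so covers groups that are Anosov for two such roots. Theorem~\ref{thm:A} needs only one root. For Anosov groups it implies the two-root statement, since the rays $\R_{\ge0}H_\alpha$ of different $\iota$-orbits meet only at $0$.
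\end{remark}

\begin{example}\label{ex:list}
1) For simple $G$, the second case of Theorem~\ref{thm:A} occurs exactly for the following roots, in Bourbaki's numbering:
\[
\begin{array}{c|c|c|c|c|c|c|c}
A_r&B_r,C_r,BC_r&D_r\ (r\ge4)&E_6&E_7&E_8&F_4&G_2\\ \hline
\alpha_1,\alpha_r&\alpha_1,\alpha_2&\alpha_2&\alpha_2&\alpha_1&\alpha_8&\alpha_1,\alpha_4&\alpha_1,\alpha_2
\end{array}
\]
Thus every $k$-Anosov subgroup of $SL(n,\R)$ or $SL(n,\mathbb C)$ with $2\le k\le n-2$ is tempered.

\noindent 2) Neither short nor long roots can be dropped from the second case. Cocompact lattices of $SO(n,1)\subset SO(n,2)$ ($n\ge3$) and of $SU(n,1)\subset SO(2n,2)$ ($n\ge2$) satisfy \eqref{T} with $H_\alpha$ along a short and a long root, respectively. They are not tempered, by the criterion of \cite{BK}. Zariski dense examples of the first kind are constructed in \cite{FO}.
\end{example}

The answer to the second question has no exceptions.

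\begin{thmalph}[absence of joint eigenvalues]\label{thm:B}
If \eqref{T} holds for some $\alpha$, then $L^2(\Gamma\backslash X)$ contains no nonzero joint eigenfunction. Equivalently, no irreducible subrepresentation of $L^2(\Gamma\backslash G)$ has a nonzero $K$-fixed vector.
\end{thmalph}

\begin{remark}
Weich and Wolf \cite{WW} excluded joint eigenvalues with $\re\lambda=0$, assuming a wandering point in the regular or Furstenberg boundary. Edwards and Oh \cite{EO}, and then Edwards, Fraczyk, Lee and Oh \cite{EFLO}, excluded \emph{positive} square integrable eigenfunctions for Zariski dense groups of infinite covolume. Theorem~\ref{thm:B} covers all parameters and does not require \eqref{D}, which fails for the first group of Example~\ref{ex:list} 2).
\end{remark}

When \eqref{D} does hold, the conclusion of \cite{WW} can be strengthened.

\begin{thmalph}[absolute continuity]\label{thm:C}
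For any discrete $\Gamma$ satisfying \eqref{D}, the restriction of $\mathbf E$ to $i\fa^*/W$ is absolutely continuous with respect to Lebesgue measure.
\end{thmalph}

\begin{coralph}\label{cor:D}
If $G$ is simple of real rank at least three and $\Gamma$ is Borel Anosov, then the Laplacian on $\Gamma\backslash X$ has purely absolutely continuous spectrum.
\end{coralph}

We do not treat arbitrary Zariski dense groups of infinite covolume. Nor do we decide which roots in Example~\ref{ex:list} admit non-tempered groups. Eigenvalues of the Laplacian alone, as opposed to joint eigenvalues, are excluded only when Theorems~\ref{thm:A} 1) and \ref{thm:C} both apply.

Our starting point is the method of Kobayashi and Oshima \cite{KO}. They bound multiplicities on $G/H$ by taking boundary values of eigenfunctions on an open $H$-orbit in a flag variety. By the Holmgren principle, nothing is lost in this restriction. We replace the open orbit by a wandering set of $\Gamma$, which in general lies on a wall at infinity rather than in $G/P$. Applied wall by wall, the Holmgren principle shows that the growth rate of an eigenfunction is governed by a $1$-Lipschitz function on the Tits building. Related arguments across walls appear in the study of discrete series for symmetric spaces \cite{OM,O}. We use the expansions of van den Ban and Schlichtkrull \cite{BS1,BS2}, as does \cite{WW}. The dynamical part adapts the balanced thickenings of Kapovich, Leeb and Porti \cite{KLP,KL}.

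Section~\ref{sec:2} proves a lower bound for the growth of any eigenfunction, and Section~\ref{sec:3} an upper bound at wandering points. In Section~\ref{sec:4} we find enough wandering points to put the two bounds in conflict, which gives Theorems~\ref{thm:A} and \ref{thm:B}. Section~\ref{sec:5} contains the proofs of Theorem~\ref{thm:C} and Corollary~\ref{cor:D}. Two standard lemmas are proved in the Appendix.

\section{A lower bound of the growth at infinity}\label{sec:2}

For $g\in G$ and $Z\in\fa$, let $g\cdot Z$ be the asymptote class of the ray $t\mapsto g\exp(tZ)o$, of speed $|Z|$. These classes form the Euclidean cone $\mathcal C$ over the Tits building of $X$. The dominant conjugate of $Z$ is the \emph{type} of $g\cdot Z$. We put
\[
\ang y{y'}:=|y|\,|y'|\cos\angle(y,y'),
\]
where $\angle$ is the Tits angle. This pairing is $G$-invariant. Any two points of $\mathcal C$, or any two chambers, lie in an \emph{apartment} $g\cdot\fa$, on which the pairing is the Euclidean one. For fixed types it is upper semicontinuous on the corresponding product of flag varieties.

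For a proper parabolic subgroup $Q\supset P$, let $\fa_Q$ be its split component and $\fa_Q^+$ the corresponding open face of the dominant chamber. The stabilizer of $e\cdot Z$ is $Q$ for every $Z\in\fa_Q^+$.

Let $f$ be a joint eigenfunction on $X$ with parameter $\lambda$. We assume that it has \emph{at most exponential growth}: $|f(g)|\le Ce^{Cd(go,o)}$. Put $\mathcal X=W\lambda-\mathbb N\Delta$, ordered by $\mathbb N\Delta$. We recall the following results, with exponents shifted by $\rho$.

\begin{fact}[{\cite{BS1}, \cite[\S\S1--4]{BS2}}]\label{fact}
For each $Q$ and each $\eta\in\mathcal X|_{\fa_Q}$ there is a polynomial $p_{Q,\eta}$ on $\fa_Q$ with values in $\mathcal D'(G)$ such that
\begin{equation}\label{eq:exp}
e^{\rho(Z_t)}\int_G\psi(g)f(g\exp Z_t)\,dg\ \sim\ \sum_\eta\ang{p_{Q,\eta}(Z_t)}{\psi}\,e^{\eta(Z_t)}\qquad(t\to\infty)
\end{equation}
for $\psi\in C_c^\infty(G)$ and $Z_t=tZ+Z'$, where $Z\in\fa_Q^+$ and $Z'\in\fa_Q$. Write $p_\xi=p_{P,\xi}$. For every nonempty open $U\subset G$ the following hold.

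\noindent{\rm a)} The support of $p_{Q,\eta}$ is right $Q$-invariant. Moreover, $p_{Q,\eta}$ vanishes on $U$ if and only if $p_\xi$ vanishes on $U$ for all $\xi\in\mathcal X$ with $\xi|_{\fa_Q}=\eta$.

\noindent{\rm b)} The maximal elements of $\{\xi\in\mathcal X:p_\xi|_U\ne0\}$ belong to $W\lambda$.

\noindent{\rm c)} If all $p_\xi$ vanish on $U$, then $f=0$.
\end{fact}

Statement c) is the Holmgren principle, and the ``if'' part of a) is the same principle for a Levi subgroup.

For $Z\in\fa_Q^+$ define the \emph{growth rate} of $f$ at $g\cdot Z$ by
\[
E_f(g\cdot Z):=\sup\{\re\eta(Z):g\in\supp p_{Q,\eta}\}.
\]
By a), this is a well-defined function on $\mathcal C\setminus\{0\}$. The goal of this section is the following estimate.

\begin{theorem}\label{thm:lower}
If $f\ne0$, there is a point $y_0\in\mathcal C$ of type $\re\lambda$ such that
\[
E_f(y)\ge\ang{y_0}{y}\qquad\text{for all }y\in\mathcal C\setminus\{0\}.
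\]
\end{theorem}

We first compute $E_f$ on one closed chamber.

\begin{lemma}\label{lem:chamber}
Let $f\neq0$ and $g\in G$. The set $\mathcal E(g):=\{\nu\in W\lambda:g\in\supp p_\nu\}$ is nonempty, and for every dominant $Z\ne0$,
\[
E_f(g\cdot Z)=\max_{\nu\in\mathcal E(g)}\re\nu(Z).
\]
\end{lemma}

\begin{proof}
Choose a neighborhood $U$ of $g$ on which $p_\nu$ vanishes for the finitely many $\nu\in W\lambda\setminus\mathcal E(g)$. By b), every $\xi$ with $p_\xi|_U\ne0$ lies in $\mathcal E(g)-\mathbb N\Delta$. Hence $\mathcal E(g)\neq\emptyset$ by c).

Let $Z\in\fa_Q^+$. If $\re\eta(Z)$ exceeds the stated maximum, then $p_\xi|_U=0$ for all $\xi$ restricting to $\eta$. So $p_{Q,\eta}|_U=0$ by a). Conversely, let $\nu\in\mathcal E(g)$ and $\eta=\nu|_{\fa_Q}$. By a), $p_{Q,\eta}$ vanishes on no neighborhood of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $\re\lambda=0$, then $E_f=0$ by the lemma, and we take $y_0=0$. Assume that $Z_0:=\re\lambda\ne0$.

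All the vectors $\re\nu$, $\nu\in W\lambda$, have length $|Z_0|$. We may therefore write
\[
E_f(y)=|Z_0|\,|y|\cos\vartheta(y),\qquad 0\le\vartheta(y)\le\pi,
\]
and the lemma gives $\vartheta(g\cdot Z)=\min_{\nu\in\mathcal E(g)}\angle(\re\nu,Z)$ for dominant $Z$. Thus $\vartheta$ is $1$-Lipschitz for the Tits angle on each closed chamber. Any two directions are joined in an apartment by a shortest arc, which is a finite union of arcs in closed chambers. So $\vartheta$ is $1$-Lipschitz on the whole building. It remains to find $y_0$ of type $Z_0$ with $\vartheta(y_0)=0$, for then $\vartheta(y)\le\angle(y_0,y)$.

Suppose there is no such point, and let $Z_0\in\fa_Q^+$. Then $p_{Q,\eta}=0$ whenever $\re\eta(Z_0)\ge|Z_0|^2$. Take a right $K$-invariant $\psi$ with $\int\psi f\ne0$. By the mean value property,
\[
\int_G\psi(g)f(g\exp tZ_0)\,dg=\varphi_\lambda(\exp tZ_0)\int_G\psi f,
\]
where $\varphi_\lambda$ is the spherical function. Now \eqref{eq:exp} shows that $e^{t(\rho-\lambda)(Z_0)}\varphi_\lambda(\exp tZ_0)\to0$.

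On the other hand, $\re\ang\lambda\beta>0$ for all roots $\beta$ of the unipotent radical of $Q$, and $\re\lambda$ vanishes on the coroots of its Levi subgroup. By Langlands' lemma \cite[Lemma 7.23]{Kn}, the limit is therefore the partial $c$-function of $Q$ at $\lambda$. This is nonzero by the Gindikin--Karpelevich formula, a contradiction.
\end{proof}

\section{An upper bound at wandering points}\label{sec:3}

In this section $\Gamma$ is an arbitrary discrete subgroup.

\begin{definition}
Let $Z\ne0$ be dominant. The point $g\cdot Z$ is \emph{wandering} if there are a relatively compact open neighborhood $U$ of $g$ and $T>0$ such that
\[
D:=\bigcup_{t\ge T}U\exp(tZ)K
\]
meets only finitely many of its $\Gamma$-translates $\gamma D$, $\gamma\in\Gamma$.
\end{definition}

We shall use generalized eigenfunctions in the following form (cf.\ \cite{B}). Let $u\in L^2(\Gamma\backslash X)$ be such that $\mu:=\ang{\mathbf E(\cdot)u}u$ has compact support. Identify the cyclic subspace generated by $u$ with $L^2(\mu)$, and let $\Pi$ be the orthogonal projection onto it.

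\begin{lemma}\label{lem:GK}
Every joint eigenfunction in $L^2(\Gamma\backslash X)$ has at most exponential growth. For $\mu$-almost every $\lambda$ there is a joint eigenfunction $f_\lambda\ne0$ on $\Gamma\backslash X$, with parameter $\lambda$ and of at most exponential growth, such that $(\Pi F)(\lambda)=\ang F{f_\lambda}$ for compactly supported $F\in L^2(\Gamma\backslash X)$.
\end{lemma}

\begin{lemma}\label{lem:vol}
Let $U\subset G$ be relatively compact and open, and $\psi\in C_c^\infty(U)$. There is a constant $C$ such that, for all dominant $Z$ and all $F\in L^2_{\rm loc}(X)$,
\[
\Big|e^{\rho(Z)}\int_G\psi(g)F(g\exp Z)\,dg\Big|^2\le C\int_{U\exp(Z)K}|F|^2 .
\]
\end{lemma}

Both lemmas are proved in the Appendix. The main result of this section is:

\begin{theorem}\label{thm:upper}
{\rm 1)} If $f\in L^2(\Gamma\backslash X)$ is a nonzero joint eigenfunction, then $E_f(y)<0$ at every wandering point $y$.

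\noindent{\rm 2)} Fix a countable set $\mathcal Z$ of nonzero dominant vectors. For $\mu$-almost every $\lambda$, we have $E_{f_\lambda}(y)\le0$ at every wandering point $y$ whose type lies in $\mathcal Z$.
\end{theorem}

\begin{proof}
Let $Z\in\fa_Q^+$, $U$, $T$ and $D$ be as in the definition, and let $\psi\in C_c^\infty(U)$. Define compactly supported functions $J_t\in L^2(\Gamma\backslash X)$ by
\[
\ang F{J_t}=e^{t\rho(Z)}\int_G\psi(g)F(g\exp tZ)\,dg .
\]
The map $D\to\Gamma\backslash G$ has fibers of bounded size. Points of $U\exp(tZ)o$ lie at distance $t|Z|+O(1)$ from $o$, so each belongs to this set only for $t$ in an interval of bounded length. Lemma~\ref{lem:vol} now gives
\begin{equation}\label{eq:bessel}
\|J_t\|\le C\quad(t\ge T),\qquad \int_T^\infty|\ang F{J_t}|^2\,dt\le C\|F\|^2 .
\end{equation}

1) By \eqref{eq:exp}, $\ang f{J_t}$ is a finite sum of terms $q_z(t)e^{zt}$, with $q_z$ a polynomial and $\re z\ge0$, plus an exponentially small remainder. It is square integrable by \eqref{eq:bessel}, so every $q_z$ vanishes.

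Apply this to the right translates of $\psi$ by $\exp(-Z')$, for small $Z'\in\fa_Q$. We get
\[
\sum_{\eta(Z)=z}\ang{p_{Q,\eta}(tZ+Z')}\psi\,e^{\eta(Z')}=0\qquad(\re z\ge0).
\]
Exponential polynomials in $Z'$ with distinct exponents are linearly independent. Hence $p_{Q,\eta}|_U=0$ whenever $\re\eta(Z)\ge0$, which is the assertion.

2) We have $\int|\ang{f_\lambda}{J_t}|^2d\mu(\lambda)=\|\Pi J_t\|^2\le C^2$. By Fubini's theorem,
\[
\int_T^\infty t^{-2}|\ang{f_\lambda}{J_t}|^2\,dt<\infty
\]
for almost every $\lambda$. This forces $q_z=0$ for $\re z>0$.

For each $Z\in\mathcal Z$, the set of $g$ with $g\cdot Z$ wandering is covered by countably many of the sets $U$. Each $C_c^\infty(U)$ has a countable dense subset. So, outside one null set, the coefficients $q_z$ with $\re z>0$ vanish for all these $Z$ and $U$ and all $\psi\in C_c^\infty(U)$. We conclude as in 1).
\end{proof}

\section{Wandering points of transverse subgroups}\label{sec:4}

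Assume \eqref{T} and write $H=H_\alpha$. We identify $G/P_\alpha$ with the set of points of type $H$ in $\mathcal C$. Since $\iota H=H$, opposite points $\zeta,\zeta'$ of $G/P_\alpha$ make the Tits angle $\pi$. The triangle inequality then gives
\begin{equation}\label{eq:anti}
\ang y\zeta+\ang y{\zeta'}\le0\qquad(y\in\mathcal C).
\end{equation}

For a chamber $c=gP$ and a dominant vector $Y$, put $c(Y)=g\cdot Y$. An \emph{open panel} is a set $g\cdot\fa_Q^+$ with $\dim\fa_Q=\dim\fa-1$. Its points are nonzero because the rank is at least two. The chambers adjacent to it form the sphere $gQ/P$, which has positive dimension.

\begin{proposition}\label{prop:wander}
Let $\zeta\in\Lambda$, and let $\mathbb A$ be an apartment containing $\zeta$. There is a nonempty union $\mathcal W$ of open panels of $\mathbb A$ such that:

\noindent{\rm 1)} all points of $\mathcal W$ are wandering, and $-\mathcal W=\mathcal W$;

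\noindent{\rm 2)} either $\mathcal W$ spans $\mathbb A$, or $H$ is proportional to a root and $\mathcal W$ spans $\zeta^\perp$.
\end{proposition}

Any sequence of distinct elements of $\Gamma$ has a subsequence $\gamma_n$ with limit points $\zeta_\pm\in\Lambda$ in the following sense: $\gamma_n\zeta'\to\zeta_+$, locally uniformly for $\zeta'$ opposite to $\zeta_-$. This is immediate from the Cartan decomposition and \eqref{T}. The next lemma is a form of the key lemma of \cite{KLP} on dynamical relations.

\begin{lemma}\label{lem:dyn}
If $c_n\to c$ and $\gamma_nc_n\to c'$ in $G/P$, then
$\ang{c'(Y)}{\zeta_+}+\ang{c(Y)}{\zeta_-}\ge0$ for every dominant $Y$.
\end{lemma}

\begin{proof}
In an apartment containing $c$ and $\zeta_-$, let $\zeta'=-\zeta_-$. Choose $h_n\to e$ in $G$ with $h_nc=c_n$. Then $\gamma_nh_n\zeta'\to\zeta_+$. Upper semicontinuity gives
\[
\ang{c'(Y)}{\zeta_+}\ge\limsup_n\ang{\gamma_nh_nc(Y)}{\gamma_nh_n\zeta'}=\ang{c(Y)}{\zeta'}=-\ang{c(Y)}{\zeta_-}.\qedhere
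\]
\end{proof}

\begin{lemma}\label{lem:panel}
Suppose an open panel is adjacent to chambers $c_\pm$ with
\[
\ang{c_+(Y)}\zeta>0>\ang{c_-(Y)}\zeta
\]
for some $\zeta\in\Lambda$ and some dominant $Y$. Then all its points are wandering.
\end{lemma}

\begin{proof}
Let the panel be $g\cdot\fa_Q^+$. We claim that, for every $\zeta'\in\Lambda$,
\begin{equation}\label{eq:neg}
\ang{c(Y)}{\zeta'}<0\quad\text{for all $c\in gQ/P$ with at most one exception.}
\end{equation}
The inequality holds for $c=c_-$ if $\zeta'=\zeta$, and for $c=c_+$ if $\zeta'\ne\zeta$, by \eqref{eq:anti}. By semicontinuity it holds on a nonempty open subset of the sphere $gQ/P$. Fix a chamber containing $\zeta'$. All members of $gQ/P$ except the one nearest to it are in the same relative position to it, and so give the same value of $\ang{c(Y)}{\zeta'}$. This proves \eqref{eq:neg}.

Let $Z\in\fa_Q^+$ and $a_t=\exp tZ$. If $g\cdot Z$ is not wandering, there are distinct $\gamma_n\in\Gamma$ with
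\begin{equation}\label{eq:return}
\gamma_n\,g_na_{t_n}k_n=g_n'a_{t_n'},\qquad g_n,g_n'\to g,\quad t_n,t_n'\to\infty,\quad k_n\to k\in K.
\end{equation}
Pass to a subsequence with limit points $\zeta_\pm$.

Let $\bar N_Q$ be the unipotent radical opposite to that of $Q$. On the open dense set $\mathcal O=\bar N_QQ/P$, the maps $a_t$ converge locally uniformly to the projection $\pi:\mathcal O\to Q/P$. The fibers of $\pi$ are nowhere dense. By \eqref{eq:neg} we can choose $b\in\mathcal O\cap k^{-1}\mathcal O$ such that $c'=g\pi(b)$ and $c=g\pi(kb)$ satisfy
\[
\ang{c'(Y)}{\zeta_+}<0,\qquad\ang{c(Y)}{\zeta_-}<0 .
\]
But $c_n:=g_na_{t_n}k_nb\to c$, and $\gamma_nc_n=g_n'a_{t_n'}b\to c'$. This contradicts Lemma~\ref{lem:dyn}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wander}]
Identify $\mathbb A$ with $\fa$ so that $\zeta=H$. Let $Y$ be regular dominant with $\ang{wY}H\ne0$ for all $w\in W$. Color the chamber containing $wY$ by the sign of $\ang{wY}H$. The dominant chamber is positive, and both colors occur because $\sum_wwY=0$.

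Let $\mathcal W$ be the union, over all such $Y$, of the open panels that separate two chambers of different colors. It is nonempty, and it consists of wandering points by Lemma~\ref{lem:panel}. Replacing $Y$ by $\iota Y$ shows that $-\mathcal W=\mathcal W$.

Suppose $\mathcal W$ does not span $\fa$. Then it spans a single wall $\beta^\perp$, with $\beta$ a positive root. Two chambers on the same side of this wall are joined by a gallery that does not cross it, so they have the same color for every $Y$. Hence $\ang{wY}H$ and $\ang{wY}\beta$ always have the same sign. The vectors $wY$ are dense in $\fa$, so $H\in\R_{>0}\beta$.
\end{proof}

If $\Gamma$ is finite, every point is wandering, and the conclusions of the proposition hold for any $\zeta$ of type $H$. In the next two proofs, fix $\zeta\in\Lambda$, or any $\zeta$ of type $H$ if $\Gamma$ is finite.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
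Let $f\ne0$ be a square integrable joint eigenfunction. Take $y_0$ as in Theorem~\ref{thm:lower}, and apply Proposition~\ref{prop:wander} to an apartment containing $y_0$ and $\zeta$. Since $-\mathcal W=\mathcal W$, some $y\in\mathcal W$ satisfies $\ang{y_0}y\ge0$. Then $E_f(y)\ge0$, contrary to Theorem~\ref{thm:upper}~1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal Z$ be a countable set that is dense in every face $\fa_Q^+$ of codimension one. Let $\mu$ and $f_\lambda$ be as in Lemma~\ref{lem:GK}, with $\lambda$ outside the null set of Theorem~\ref{thm:upper}~2). Take $y_0$ for $f_\lambda$ as in Theorem~\ref{thm:lower}, and an apartment containing $y_0$ and $\zeta$. The two bounds give
\[
\ang{y_0}y\le E_{f_\lambda}(y)\le0
\]
for a dense set of $y\in\mathcal W$. As $-\mathcal W=\mathcal W$, the point $y_0$ is orthogonal to $\mathcal W$.

By Proposition~\ref{prop:wander}~2), either $y_0=0$, or $H$ is proportional to a root and $y_0\in\R\zeta$. The type of $y_0$ is $\re\lambda$, and both $\zeta$ and $-\zeta$ have type $H$. So the asserted condition on $\re\lambda$ holds $\mu$-almost everywhere. It is a closed condition, and the supports of the measures $\mu$ cover a dense subset of $\sigma(\Gamma)$. It therefore holds on all of $\sigma(\Gamma)$.

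In case 1), every $K$-invariant $u$ now satisfies $|\ang{g\cdot u}u|\le\|u\|^2\varphi_0(g)$. Each function in $C_c(\Gamma\backslash G)$ is dominated by a nonnegative $K$-invariant one. Its matrix coefficients thus lie in $L^{2+\varepsilon}(G)$ for all $\varepsilon>0$, and $L^2(\Gamma\backslash G)$ is tempered by \cite{CHH}.
\end{proof}

\section{Absolute continuity of the spectrum}\label{sec:5}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $gP$ lie in the open set of \eqref{D}, and put $\fa_T=\{Z:\beta(Z)\ge T\text{ for all }\beta\in\Delta\}$. For a small neighborhood $U$ of $g$ and large $T$, the set $U\exp(\fa_T)K$ meets only finitely many of its translates. Otherwise we obtain \eqref{eq:return} with $a_{t_n},a_{t_n'}$ replaced by elements on which all simple roots tend to infinity. Applying that identity to a generic point of $G/P$ gives $c_n\to gP$ and $\gamma_nc_n\to gP$, contradicting properness.

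For $\psi\in C_c^\infty(U)$ define $J_Z$ by $\ang F{J_Z}=e^{\rho(Z)}\int\psi(x)F(x\exp Z)\,dx$. As in \eqref{eq:bessel},
\begin{equation}\label{eq:bessel2}
\|J_Z\|\le C\quad(Z\in\fa_T),\qquad\int_{\fa_T}|\ang F{J_Z}|^2\,dZ\le C\|F\|^2 .
\end{equation}

Let $\mu$ be as in Lemma~\ref{lem:GK} and supported on $i\fa^*/W$. Choose Borel representatives $\lambda\in i\fa^*$. By Fubini's theorem, almost every regular dominant $Z_1$ separates the points of $W\lambda$ for $\mu$-almost every $\lambda$. For such $Z_1$ and any $Z\in\fa$, \eqref{eq:exp} reads
\[
\ang{f_\lambda}{J_{tZ_1+Z}}=\sum_{\nu\in W\lambda}b_\nu(tZ_1+Z)\,e^{\nu(tZ_1+Z)}+o(1),
\]
where $b_\nu=\ang{p_\nu}\psi$ is a polynomial. The left side is bounded in $L^2(\mu)$ as $t\to\infty$. Apply Fatou's lemma to its mean square over $t\in[R,2R]$. It follows that $b_\nu(tZ_1+Z)$ is independent of $t$ for almost every $\lambda$. Letting $Z_1$ run through a basis and $Z$ through a countable dense set, we see that the $b_\nu$ are constants.

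Fix $w\in W$, and write $\nu=w\lambda$ and $b(\lambda)=b_{w\lambda}$. The averages
\[
B_R(\lambda,Z):=\frac1R\int_R^{2R}e^{-t\nu(Z_1)}\ang{f_\lambda}{J_{tZ_1+Z}}\,dt
\]
are bounded in $L^2(\mu)$ and converge almost everywhere to $b(\lambda)e^{\nu(Z)}$. Hence $b\in L^2(\mu)$, and the convergence also holds weakly.

Apply \eqref{eq:bessel2} to the functions $F=\Pi^*(\bar b\,e^{-t\nu(Z_1)})$, which all have norm $\|b\|$, and average over $t$. For any ball $\mathcal B\subset\fa$ and all large $R$ this gives
\[
\int_{\mathcal B}\Big|\int\bar b\,B_R(\cdot,Z)\,d\mu\Big|^2dZ\le C\|b\|^2 .
\]
Let $R\to\infty$ and then $\mathcal B\uparrow\fa$. By Fatou's lemma, the Fourier transform of the finite measure $\nu_*(|b|^2\mu)$ is square integrable. So $|b|^2\mu$ is absolutely continuous.

Finally, let $w$ run through $W$ and $\psi$ through a countable dense subset of $C_c^\infty(U)$. By Lemma~\ref{lem:chamber}, for almost every $\lambda$ one of the resulting numbers $b(\lambda)$ is nonzero. Thus $\mu$ is absolutely continuous.
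\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
A Borel Anosov group satisfies \eqref{T} for every $\alpha$. In rank at least three some $H_\alpha$ is not proportional to a root, by Example~\ref{ex:list}. Hence $\sigma(\Gamma)\subset i\fa^*/W$ by Theorem~\ref{thm:A}.

By \cite{KLP}, a Borel Anosov group satisfies \eqref{D} whenever the Weyl group has an irreducible factor not of type $A_1$, $B_2$ or $G_2$. So $\mathbf E$ is absolutely continuous by Theorem~\ref{thm:C}, and so is its image under $\lambda\mapsto|\rho|^2+|\lambda|^2$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:GK}}
Let $r(x)$ be the distance from $x\in\Gamma\backslash X$ to the image of $o$. For $k\in C_c^\infty(K\backslash G/K)$, let $R_k$ be the convolution operator that acts on eigenfunctions by the spherical transform $\hat k(\lambda)$.

For compact $B\subset G$, the number of elements of $\Gamma$ in $gBB^{-1}g^{-1}$ grows at most exponentially in $d(go,o)$. Therefore
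\begin{equation}\label{eq:sob}
|(R_kF)(x)|\le Ce^{Cr(x)}\|F\|.
\end{equation}
Choosing $k$ with $\hat k(\lambda)\ne0$ proves the first assertion.

Volumes of balls also grow at most exponentially. So for large $c$ and $m=e^{-cr}$, \eqref{eq:sob} shows that $mR_k$ is Hilbert--Schmidt. Taking adjoints, the same holds for $R_km$. Choose $k$ with $\hat k$ nowhere zero on $\supp\mu$. Then $\Pi m=\hat k^{-1}\Pi R_km$ is Hilbert--Schmidt. Its kernel provides a measurable family $f_\lambda$ with $mf_\lambda\in L^2$ and $(\Pi F)(\lambda)=\ang F{f_\lambda}$ for compactly supported $F$.

Apply the identity $\Pi R_k=\hat k\,\Pi$ to countable dense sets of $k$ and $F$. It shows that almost every $f_\lambda$ is a joint eigenfunction with parameter $\lambda$. The local estimate behind \eqref{eq:sob} turns $mf_\lambda\in L^2$ into an exponential bound. Since $\Pi$ is onto, $f_\lambda\ne0$ almost everywhere.\qed

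\subsection{Proof of Lemma~\ref{lem:vol}}
Put $a=\exp Z$. By the Cauchy--Schwarz inequality and the right $K$-invariance of $F$,
\[
\Big|\int\psi(g)F(ga)\,dg\Big|^2\le\|\psi\|^2\int_{UaK}|F(g)|^2\,\vol\{k\in K:gka^{-1}\in U\}\,dg .
\]
Let $B$ be a compact set containing $U^{-1}U$ and $K\exp\{Z':|Z'|\le1\}$. The inner volume is at most $v:=\vol\{k:aka^{-1}\in B\}$.

For $g\in BaK$ we have $\vol\{k:gka^{-1}\in BB\}\ge v$. Integrating over $g$ gives $v\cdot\vol(BaK)\le\vol(BB)$. The integration formula for the Cartan decomposition gives $\vol(BaK)\ge c\,e^{2\rho(Z)}$. Hence $v\le Ce^{-2\rho(Z)}$.\qed

\begin{thebibliography}{99}\small
\bibitem{BS1} E. P. van den Ban and H. Schlichtkrull, Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces, J. Reine Angew. Math. 380 (1987).
\bibitem{BS2} E. P. van den Ban and H. Schlichtkrull, Local boundary data of eigenfunctions on a Riemannian symmetric space, Invent. Math. 98 (1989).
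\bibitem{BK} Y. Benoist and T. Kobayashi, Tempered reductive homogeneous spaces, J. Eur. Math. Soc. 17 (2015).
\bibitem{B} J. Bernstein, On the support of Plancherel measure, J. Geom. Phys. 5 (1988).
\bibitem{CZZ} R. Canary, T. Zhang and A. Zimmer, Patterson--Sullivan measures for transverse subgroups, J. Mod. Dyn. 20 (2024).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, J. Reine Angew. Math. 387 (1988).
\bibitem{EFLO} S. Edwards, M. Fraczyk, M. Lee and H. Oh, Infinite volume and atoms at the bottom of the spectrum, C. R. Math. 362 (2024).
\bibitem{EO} S. Edwards and H. Oh, Temperedness of $L^2(\Gamma\backslash G)$ and positive eigenfunctions in higher rank, Commun. Amer. Math. Soc. 3 (2023).
\bibitem{FO} M. Fraczyk and H. Oh, Zariski dense non-tempered subgroups in higher rank of nearly optimal growth, preprint (2024).
\bibitem{GW} O. Guichard and A. Wienhard, Anosov representations: domains of discontinuity and applications, Invent. Math. 190 (2012).
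\bibitem{KL} M. Kapovich and B. Leeb, Finsler bordifications of symmetric and certain locally symmetric spaces, Geom. Topol. 22 (2018).
\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, Dynamics on flag manifolds: domains of proper discontinuity and cocompactness, Geom. Topol. 22 (2018).
\bibitem{KMO} D. M. Kim, Y. Minsky and H. Oh, Tent property of the growth indicator functions and applications, Geom. Dedicata 218 (2024).
\bibitem{Kn} A. W. Knapp, Representation Theory of Semisimple Groups, Princeton Univ. Press, 1986.
\bibitem{KO} T. Kobayashi and T. Oshima, Finite multiplicity theorems for induction and restriction, Adv. Math. 248 (2013).
\bibitem{LP} P. Lax and R. Phillips, The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces, J. Funct. Anal. 46 (1982).
\bibitem{LWW} C. Lutsko, T. Weich and L. Wolf, Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces, preprint (2024).
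\bibitem{O} T. Oshima, Asymptotic behavior of spherical functions on semisimple symmetric spaces, Adv. Stud. Pure Math. 14 (1988).
\bibitem{OM} T. Oshima and T. Matsuki, A description of discrete series for semisimple symmetric spaces, Adv. Stud. Pure Math. 4 (1984).
\bibitem{WW} T. Weich and L. Wolf, Absence of principal eigenvalues for higher rank locally symmetric spaces, Comm. Math. Phys. 403 (2023).
\bibitem{W} L. Wolf, The limit cone and bounds on the growth indicator function, preprint (2025).
\end{thebibliography}
\end{document}
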